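\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{mprop}[mtheorem]{Proposition}
\newtheorem{mcor}[mtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\PL}{\mathsf{L}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\ov}{\overline}
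\newcommand{\gen}[1]{\langle #1\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Recognizing saturated fusion systems from their abelian subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for $p\geq 13$, a saturated fusion system over a given $p$-group is determined up to isomorphism by its morphisms between abelian subgroups. This fails for $p=7$ and $p=11$. For every odd prime, the morphisms between elementary abelian subgroups determine the stable homotopy type of the classifying space, but not the fusion system. Unlike earlier theorems on control of fusion, these results do not assume that one system contains the other.
\end{abstract}

\maketitle

\section{Introduction}

A saturated fusion system records conjugation maps between all subgroups of a finite $p$-group. Much of the local theory aims to read off its structure from a small part of this information. For example, Henke \cite{He} locates the centralizer of a normal subsystem by means of the model of one constrained subsystem. We ask here how much information is needed to recover the whole fusion system, and with it all its normal subsystems, their centralizers and their products. For $p\geq 13$, the abelian subgroups turn out to be enough.

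\smallskip

\textbf{In this introduction, $\F$ and $\F'$ are saturated fusion systems over the same finite $p$-group $S$.} We say that they \emph{agree on} $A\leq S$ if $\Hom_\F(A,S)=\Hom_{\F'}(A,S)$.

\smallskip

Extending work of Quillen and of Mislin \cite{Mi}, Benson, Grodal and Henke \cite{BGH} proved that $\F'=\F$ if $p$ is odd, $\F'\subseteq\F$, and the two systems agree on elementary abelian subgroups. Henke and Liao \cite{HL} refined this using the hyperfocal subgroup. These theorems decide whether a subsystem is the whole system. They do not say whether fusion of abelian subgroups determines $\F$. Without an inclusion there is no given map from one system to the other, so an isomorphism has to be constructed. Our main result does this.

\begin{mtheorem}\label{A}
Let $p\geq 13$. Suppose $\F$ and $\F'$ agree on every elementary abelian subgroup of $S$ and on every abelian normal subgroup of $S$. Then $\F^\gamma=\F'$ for some $\gamma\in\Aut(S)$.
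\end{mtheorem}

Under the hypothesis of \cite{BGH}, but without the inclusion, there is a conclusion which holds at all primes. Recall that $\F$ has a classifying spectrum \cite{Ra}. For the fusion system of a finite group $G$, it is the $p$-completed suspension spectrum of $BG$.

\begin{mtheorem}\label{B}
Suppose $\F$ and $\F'$ agree on all elementary abelian subgroups if $p$ is odd, and on all abelian subgroups of exponent at most $4$ if $p=2$. Then their classifying spectra are homotopy equivalent. In particular, $H^*(\F;\Fp)\cong H^*(\F';\Fp)$ as modules over the Steenrod algebra.
\end{mtheorem}

In Theorem~\ref{A}, the bound on $p$ cannot be lowered, and the abelian normal subgroups cannot be omitted.

\begin{mprop}\label{C}
\begin{itemize}
\item[(a)] For $p=7$ and $p=11$, there are non-isomorphic saturated fusion systems over a group of order $p^6$ which agree on all abelian subgroups.
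\item[(b)] For every odd $p$, there are non-isomorphic saturated fusion systems over the same $p$-group which agree on all elementary abelian subgroups.
\end{itemize}
\end{mprop}

Part (a) comes from Galois' exceptional actions of $\SL_2(p)$ on $p$ points. We do not decide whether abelian subgroups suffice for $p\leq 5$.

\smallskip

Cohomology theories detect fusion of abelian subgroups \cite{Q,HKR}. We therefore obtain a converse to the stable elements theorem.

\begin{mcor}\label{D}
Let $G$ and $G'$ be finite groups with a common Sylow $p$-subgroup $S$.
\begin{itemize}
\item[(a)] Let $p\geq 13$, and let $h^*$ be complex cobordism, or Morava $E$-theory of height at least the rank of $S$. If $h^*(BG)$ and $h^*(BG')$ have the same image in $h^*(BS)$, then $\F_S(G)\cong\F_S(G')$ and $BG^\wedge_p\simeq (BG')^\wedge_p$.
\item[(b)] Let $p$ be odd. Suppose every element of either of the subrings $H^*(G;\Fp)$ and $H^*(G';\Fp)$ of $H^*(S;\Fp)$ has a $p^k$-th power in the other, for some $k$. Then $BG^\wedge_p$ and $(BG')^\wedge_p$ are stably homotopy equivalent.
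\end{itemize}
\end{mcor}

The proof of Theorem~\ref{A} follows the pattern of \cite{He}: we work first in the model of one constrained subsystem, and then study a maximal counterexample. In Section~\ref{S:Twist} we construct $\gamma$ by averaging, in the manner of Gasch\"utz. In Section~\ref{S:Equal} we show that the rest of the fusion system is then forced. The idea of bounding the action of an element on all chief factors, and of deducing control of fixed points from such a bound, is due to Glauberman; see \cite{Gl,GL}. The main external tools are Thompson's theorem on quadratic pairs and the local $C(G,T)$-theorem.

\section{Background}

\textbf{In this section, $\F$ is a saturated fusion system over $S$.}

\smallskip

We use the terminology of \cite[Part~I]{AKO}, and we write maps on the right. A finite group $G$ has \emph{characteristic $p$} if $C_G(O_p(G))\leq O_p(G)$. If $P$ is $\F$-centric and fully normalized, then $N_\F(P)$ is the fusion system of a group of characteristic $p$ with Sylow subgroup $N_S(P)$, called its \emph{model}. The model of a constrained system is unique up to an isomorphism which is the identity on the Sylow subgroup \cite[Theorem~III.5.10]{AKO}.

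For $A\leq S$, let $\mu_\F(A)$ be the largest order of the centralizer in $S$ of an $\F$-conjugate of $A$. For $\Lambda\leq\Aut(A)$, write $N_S^\Lambda(A)$ for the group of elements of $N_S(A)$ acting on $A$ as elements of $\Lambda$. By \cite[Proposition~I.5.2]{AKO},
\begin{equation}\label{nu}
\max\{|N_S^{\Lambda^\phi}(A^\phi)|\colon \phi\in\Hom_\F(A,S)\}=\mu_\F(A)\cdot|\Lambda\cap\Aut_\F(A)|_p,
\end{equation}
and the maximum is attained by some $\phi$ which extends in $\F$ to $AN_S^\Lambda(A)$.

\begin{theorem}\label{Critical}
Let $P$ be a finite $p$-group.
\begin{itemize}
\item[(a)] \emph{(Thompson \cite[Theorem~5.3.11]{Go})} There is a characteristic subgroup $C$ of $P$ with $[P,C]\leq Z(C)=C_P(C)$ and $C/Z(C)$ elementary abelian.
\item[(b)] \emph{(\cite[Theorem~2.1]{BGH})} There is a characteristic subgroup $C$ of $P$, of exponent at most $p$ (at most $4$ if $p=2$), with $[P,C]\leq Z(C)$ and the following property: every maximal abelian subgroup $A$ of $C$ is normal in $P$, and $C_{\Aut(P)}(A)$ is a $p$-group.
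\end{itemize}
\end{theorem}

The next lemma isolates an argument from \cite[Section~2]{BGH}.

\begin{lemma}\label{Extend}
Let $A\unlhd P\leq S$ with $A$ abelian.
\begin{itemize}
\item[(a)] If $P$ is $\F$-centric, then $\mu_\F(A)>|C_P(A)|$ if and only if some $p$-element of $\Aut_\F(P)\setminus\Inn(P)$ centralizes $A$.
\item[(b)] Suppose $\mu_\F(A)=|C_P(A)|$. If $\kappa\colon P\to S$ is an injective homomorphism with $\kappa|_A$ in $\F$, then $\kappa=u\phi$ with $u\in C_{\Aut(P)}(A)$ and $\phi\in\Hom_\F(P,S)$.
\end{itemize}
\end{lemma}

\begin{proof}
Both conditions in (a) are unchanged if we move $(P,A)$ by a morphism of $\F$. If $\mu_\F(A)>|C_P(A)|$, take $A$ to be fully centralized. Then $P<PC_S(A)$, so some element of $C_S(A)\setminus P$ normalizes $P$. It induces a non-inner automorphism, as $P$ is centric. For the converse, take $P$ to be fully normalized and the given $p$-element to lie in $\Aut_S(P)$. Then $C_S(A)\not\leq P$.

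In (b), the subgroup $A^\kappa$ is fully centralized and $C_S(A^\kappa)\leq P^\kappa$. By the extension axiom, $\kappa|_A$ extends to a morphism $\phi\colon P\to P^\kappa C_S(A^\kappa)=P^\kappa$ of $\F$. Set $u=\kappa\phi^{-1}$.
\end{proof}

If a group $\Gamma$ acts on a finite $p$-group $Q$, the \emph{$\Gamma$-factors} of $Q$ are the simple $\Fp\Gamma$-modules occurring in a $\Gamma$-composition series of $Q$. An element $b$ has \emph{degree at most $d$} on a module if $(b-1)^d$ annihilates it. It is \emph{quadratic} if it has degree at most $2$. If $b$ has degree at most $d_i$ on $V_i$, then it has degree at most $d_1+d_2-1$ on $\Hom(V_1,V_2)$.

\begin{lemma}\label{Degree}
Let $\Gamma$ act on a finite $p$-group $Q$, and let $N$ be a $\Gamma$-invariant $p$-subgroup of $\Aut(Q)$. If $b\in\Gamma$ has degree at most $d$ on the $\Gamma$-factors of $Q$, then it has degree at most $2d-1$ on the $\Gamma$-factors of $N$.
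\end{lemma}

\begin{proof}
Let $Q=Q_0>Q_1>\dotsb$ be part of a chief series of $Q\rtimes(N\rtimes\Gamma)$. Its factors are centralized by $QN$, so they are the $\Gamma$-factors of $Q$. Let $N_k$ be the group of $\alpha\in N$ with $[Q_i,\alpha]\leq Q_{i+k}$ for all $i$. Then $N_1=N$, and $N_k/N_{k+1}$ embeds equivariantly in $\bigoplus_i\Hom(Q_i/Q_{i+1},Q_{i+k}/Q_{i+k+1})$.
\end{proof}

\section{The proof of Theorem~\ref{B}}

\textbf{In this section, $\F$ and $\F'$ satisfy the hypothesis of Theorem~\ref{B}.}

\smallskip

Let $\mathbb{A}$ be the Burnside ring of bifree $(S,S)$-bisets with coefficients in $\Zp$. Let $\omega,\omega'\in\mathbb{A}$ be the characteristic idempotents of $\F$ and $\F'$. The classifying spectra are the stable summands of $BS$ cut out by these idempotents \cite{Ra}. By symmetry, it suffices to show that $\omega\omega'\omega$ is a unit of $\omega\mathbb{A}\omega$. This means that the idempotent
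\[\varepsilon:=\omega-\lim_{n\to\infty}(\omega\omega'\omega)^{n!}\]
is zero. Assume $\varepsilon\neq 0$, and let $P$ be a group of largest order which occurs as a point stabilizer in $\varepsilon$.

We use the modules that appear in the stable classification of Martino and Priddy \cite{MP}. Let $R_P$ be the set of injective homomorphisms $P\to S$ modulo $\Inn(S)$. Then $\Zp[R_P]$ is the span of the bifree $(P,S)$-bisets, modulo those with stabilizers of order less than $|P|$. So it is a $(\Zp\Out(P),\mathbb{A})$-bimodule. For $x\in\mathbb{A}$, the coefficient of $[\kappa]$ in $[\iota]x$ is
\[|x^{\Delta(\iota,\kappa)}|/|C_S(P^\kappa)|,\qquad\text{where }\Delta(\iota,\kappa)=\{(g^\iota,g^\kappa)\colon g\in P\}.\]
By \cite{Re}, the number $|\omega^{\Delta(\iota,\kappa)}|$ is $|S|/|\Hom_\F(P^\iota,S)|$ if $\iota$ and $\kappa$ are $\F$-conjugate, and zero otherwise. So $[\iota]\omega$ depends only on the $\F$-class of $\iota$, is supported on that class, and has coefficient sum $1$. The same holds for $\omega'$ and $\F'$.

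\smallskip

\emph{Step~1:} We examine the action of $\varepsilon$. It is non-zero by the choice of $P$. A transitive biset occurring in $\varepsilon$ acts as zero unless its stabilizers are isomorphic to $P$. In that case it has the form $S\times_PS$, so its action factors through the free module $\Zp\Out(P)$. Hence $\Zp[R_P]\varepsilon$ is a projective $\Zp\Out(P)$-module. For such a biset, the number of fixed points of $\Delta(\iota,\kappa)$ is divisible by $|C_S(P^\iota)||C_S(P^\kappa)|/|Z(P)|$. Since $\varepsilon=\omega\varepsilon$, it follows that $[\iota]\varepsilon$ is divisible by $p$ unless $P^\iota$ is $\F$-centric.

\smallskip

\emph{Step~2:} We derive a contradiction. Choose $A\unlhd P$ as in Theorem~\ref{Critical}(b), and let $U$ be the image of the $p$-group $C_{\Aut(P)}(A)$ in $\Out(P)$. Partition $R_P$ according to the $\F$-class of $\iota|_A$, which is also its $\F'$-class. The span of each part is invariant under $U$, $\omega$ and $\omega'$. Choose a part $R$ with $\Pi:=\Zp[R]\varepsilon\neq 0$, and let $R/\F$ be its set of $\F$-classes.

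By Step~1 and Nakayama's lemma, the projective $\Zp U$-module $\Pi$ is a quotient of the permutation module on the centric classes in $R/\F$. Transitive permutation modules for $p$-groups are indecomposable, so $U$ has a regular orbit on these classes. Identify $P$ with $P^\iota$ for some $\iota$ in this orbit. Then $C_{\Aut_\F(P)}(A)\leq\Inn(P)$. By Lemma~\ref{Extend}, $U$ is transitive on $R/\F$.

Hence $\Zp[R]\omega\cong\Zp[R/\F]\cong\Zp U$. The endomorphism $\omega\omega'\omega$ of this module preserves the sum of the coefficients. As $\Zp U$ is a local ring, this endomorphism is invertible. So $\Pi=0$, a contradiction. This proves Theorem~\ref{B}.

\section{Quadratic action}

\textbf{In this section, $p\geq 13$.}

\begin{theorem}[Thompson]\label{Quadratic}
Let $L$ be a finite group with $O_p(L)=1$. Suppose $L$ is generated by elements which are quadratic on a given faithful $\Fp L$-module. Then $L$ is a central product of quasisimple groups of Lie type in characteristic $p$.
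\end{theorem}

\begin{proof}
For simple modules see \cite{Th,Ti}. In general, $L$ is faithful on the sum of the composition factors, so it is a subdirect product of such central products. Then $Z(L)$ is a $p'$-group and $L/Z(L)$ is a direct product of simple groups of Lie type in characteristic $p$. As $L$ is generated by $p$-elements, it is perfect.
\end{proof}

We use standard facts about such a group $L$ and a Sylow $p$-subgroup $J$ of it; see \cite[Chapters~2 and~3]{GLS}. The center of $J$ is a product of long root subgroups. A $p$-group $T$ which acts on $L$ and normalizes $J$ permutes the nodes of the diagram of the building of $L$. As $p>3$, it has a single orbit if and only if the components have Lie rank one and are permuted transitively. In that case, every proper $T$-invariant overgroup of $J$ in $L$ normalizes $J$.

The following is the case $p\geq 5$ of the local $C(G,T)$-theorem of Bundy, Hebbinghaus and Stellmacher \cite{BHS}.

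\begin{theorem}\label{CGT}
Let $M$ have characteristic $p$ and Sylow $p$-subgroup $T\neq 1$. Suppose $M$ is not generated by the normalizers of the non-trivial characteristic subgroups of $T$. Then $M$ permutes a non-empty set of pairwise commuting subgroups $E_i=O^p(E_i)$ such that $E_i/O_p(E_i)\cong\SL_2(p^{n_i})$ and $O_p(E_i)=[O_p(M),E_i]$ is a natural module.
\end{theorem}

The next lemma is the statement that fails for $p=7$ and $p=11$.

\begin{lemma}\label{Index}
Let $K=UH$ be a finite group, where $H\leq K$ and $U$ is a $p$-subgroup. Suppose the elements of $U$ are quadratic on an $\Fp K$-module whose kernel is a $p$-group. Then $K=O_p(K)H$.
\end{lemma}

\begin{proof}
Passing to the sum of the composition factors, we may assume that $O_p(K)=1$ and that the module is faithful. Theorem~\ref{Quadratic} applies to $\gen{U^K}$. Each of its components is subnormal in $K$, so it meets $H$ in a subgroup of $p$-power index. By \cite{Gu}, a simple group of Lie type in characteristic $p\geq 13$ has no proper subgroup of $p$-power index. So $U\leq H$.
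\end{proof}

\begin{lemma}\label{Compare}
Let $H$ and $H'$ be subgroups of a finite group $\Gamma$ with a common Sylow $p$-subgroup $T$. Suppose $O_p(H)=1$, $H\not\leq H'$, and $N_H(R)=N_{H'}(R)$ whenever $1\neq R\unlhd T$. Let $\V$ be an $\Fp\Gamma$-module whose kernel is a $p$-group, and suppose that some $1\neq u\in Z(T)$ is quadratic on $\V$. Let $L$ be generated by the quadratic elements of $H$, and set $J=T\cap L$.
\begin{itemize}
\item[(a)] The components of $L$ have Lie rank one and are permuted transitively by $T$. Moreover, $H\cap H'=N_H(J)$.
\item[(b)] If also $H'\not\leq H$, then $H\leq H'O_p(\Gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
The group $H$ is faithful on $\V$, so Theorem~\ref{Quadratic} applies to $L$. We have $H=LN_H(J)$ and $N_H(J)\leq H'$, so $L\not\leq H'$. Every proper $T$-invariant parabolic subgroup of $L$ containing $J$ normalizes its unipotent radical and thus lies in $H'$. So these subgroups do not generate $L$, and $T$ has a single orbit on the nodes. Then $N_H(J)$ is a maximal subgroup of $H$, and (a) follows.

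Suppose $H'\not\leq H$. Then $O_p(H')=1$, so Theorem~\ref{Quadratic} applies also to the normal closure of $u$ in $H'$. In both groups, $u$ is a product of long root elements from distinct components. Hence there are homomorphisms $\rho\colon\SL_2(p)\to L$ and $\rho'\colon\SL_2(p)\to H'$ which send the standard transvection to $u$. Let $t$ and $t'$ be the images of a generator of the diagonal torus. They normalize $\gen{u}$, so they lie in $H\cap H'$.

As $u$ is quadratic, $\V$ has only trivial and natural composition factors under $\rho$ or $\rho'$. Since $p>5$, it is a direct sum of such modules. Thus $t$ and $t'$ act by the same scalars on the factors of $0\leq[\V,u]\leq C_\V(u)\leq\V$. By the Schur--Zassenhaus theorem, $t^c=t'$ for some $p$-element $c\in\gen{t,t'}$, and $c$ centralizes $u$. The action of $\SL_2(p)$ on a direct sum of trivial and natural modules is determined by the actions of the transvection and the torus. So $\rho^c$ and $\rho'$ define the same action on $\V$, and the image of $\rho^c$ lies in $H'O_p(\Gamma)$. This image is not contained in the solvable group $N_L(J)$. Together with $H\cap H'$ it therefore generates $H$.
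\end{proof}

\begin{definition}
Let $G$ have characteristic $p$, and set $P=O_p(G)$. An element of $G$ is \emph{small} if it has degree at most $6$ on every $G$-factor of $P$. We call $G$ \emph{active} if some small element acts quadratically and non-trivially on some $G$-factor of $P$. Otherwise $G$ is \emph{inactive}.
\end{definition}

The proof of part (b) below adapts Puig's argument in \cite[Appendix~B]{BG}.

\begin{lemma}\label{Puig}
\begin{itemize}
\item[(a)] Let $G$ be inactive, and let $Q$ be a normal $p$-subgroup with $C_{O_p(G)}(Q)\leq Q$. Every element which is quadratic on all $G$-factors of $Q$ lies in $O_p(G)$.
\item[(b)] Every finite $p$-group $T$ has a characteristic subgroup $W(T)$ which contains its centralizer in $T$ and is normal in every inactive group with Sylow $p$-subgroup $T$.
\end{itemize}
\end{lemma}

\begin{proof}
An element as in (a) is small by Lemma~\ref{Degree}, so it is trivial on the $G$-factors of $Q$. By the same lemma with $d=1$, it is trivial on all $G$-factors of $O_p(G)$. This gives (a).

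For a $p$-group $R$, set $\PL_0(R)=1$, and let $\PL_{n+1}(R)$ be generated by the abelian subgroups of $R$ normalized by $\PL_n(R)$. The even terms increase to a subgroup $\PL_*(R)$, and the odd terms decrease to a subgroup $\PL(R)\geq\PL_*(R)$. For $n\geq 1$, the group $\PL_n(R)$ contains all abelian normal subgroups of $R$, and so contains its own centralizer. If $\PL(R)\leq R_0\leq R$, then $\PL(R_0)=\PL(R)$. For these facts see \cite[Appendix~B]{BG}.

Let $G$ be inactive with Sylow subgroup $T$, and let $X\leq P:=O_p(G)$ be normal in $G$. Set $T_1=C_T(X)X/X$. We show that $Z(\PL(T_1))\unlhd G/X$. Starting with $X=1$, and repeatedly replacing $X$ by the preimage of this subgroup, we then arrive at $W(T)$.

Set $P_1=C_P(X)X/X$. The group $C_G(X)X$ is trivial on the $G$-factors of $X$ and of $P/C_P(X)X$. So, for elements of $T_1$, only the $G$-factors of $P_1$ need to be considered. An abelian subgroup of $T_1$ normalized by $\PL_{2n+1}(P_1)$ acts quadratically on that group, so it lies in $P_1$ by the proof of (a). By induction on $n$,
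\[\PL_{2n}(T_1)\leq\PL_{2n}(P_1)\leq\PL_{2n+1}(P_1)\leq\PL_{2n+1}(T_1).\]
As $Z(\PL(T_1))\leq\PL_*(T_1)$, we get $Z(\PL(T_1))\leq Y:=Z(\PL(P_1))$.

Choose $C\leq P_1$ as in Theorem~\ref{Critical}(a), and set $Z=Z(C)$. Choose a $T_1$-invariant subgroup $A$ with $A=C_C(A)$. Let $b$ lie in an abelian subgroup of $T_1$ normalized by $\PL_*(T_1)$. Since $Y$, $Z$ and $A$ lie in $\PL_*(T_1)$, the element $b$ is quadratic on each of them. As $C/A$ embeds in $\Hom(A/Z,Z)$, the degree of $b$ on $C/Z$ is at most $2+3=5$. As $C_{P_1}(Z)/Z$ embeds in $\Hom(C/Z,Z)$, the degree of $b$ on it is at most $6$. By Lemma~\ref{Degree}, the degree on the $G$-factors of $P_1/C_{P_1}(Z)$ is at most $3$. So $b$ is small, and hence trivial on the $G$-factors of $Y$.

Let $G_0$ be the kernel of the action of $C_G(X)X/X$ on the $G$-factors of $Y$, and set $T_0=T_1\cap G_0$. We have shown that $\PL(T_1)\leq T_0$, so $\PL(T_1)=\PL(T_0)$. As $G_0=C_{G_0}(Y)T_0$, the Frattini argument gives $G/X=C_{G_0}(Y)N_{G/X}(T_0)$. Both factors normalize $Z(\PL(T_1))$.
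\end{proof}

\section{The construction of the automorphism}\label{S:Twist}

\textbf{In this section, $p$, $\F$ and $\F'$ satisfy the hypothesis of Theorem~\ref{A}.}

\begin{definition}
A \emph{local group} of $\F$ is a group $M$ of characteristic $p$ with a Sylow $p$-subgroup $T\leq S$ such that $O_p(M)$ is $\F$-centric and $\F_T(M)\subseteq\F$.

Given an abelian normal subgroup $D$ of $S$, an elementary abelian subgroup $A\leq S$ is \emph{accessible} if $|A:A\cap D|\leq p$, or if $[D,a,a,a]=1$ for all $a\in A$.
\end{definition}

\begin{prop}\label{Twist}
There are $\gamma\in\Aut(S)$ and $D=C_S(D)\unlhd S$ such that $\F_1:=\F^\gamma$ and $\F_2:=\F'$ have the following properties.
\begin{itemize}
\item[(H1)] If $M$ is an inactive local group of $\F_i$ with Sylow subgroup $S$, then $\F_S(M)\subseteq\F_{3-i}$.
\item[(H2)] If $A$ and $B$ are accessible, then $\Hom_{\F_1}(A,B)=\Hom_{\F_2}(A,B)$ and $\mu_{\F_1}(A)=\mu_{\F_2}(A)$.
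\end{itemize}
\end{prop}

\begin{proof}
Let $X$ be the largest subgroup of $S$ which is normal in every inactive local group of $\F$ or $\F'$ with Sylow subgroup $S$. Then $W(S)\leq X\unlhd S$, so $X$ is centric in both systems. Let $G$ and $G'$ be the models of $N_\F(X)$ and $N_{\F'}(X)$. Set
\[H=\Aut_\F(X),\quad H'=\Aut_{\F'}(X),\quad K=\gen{H,H'},\quad N=O_p(K).\]

\emph{Step~1:} We determine the structure of $K$. Consider the set of elements of $S$ which are quadratic on all $K$-factors of $X$. For each group $M$ in the definition of $X$, this set lies in $O_p(M)$ by Lemma~\ref{Puig}(a), and it is therefore $M$-invariant. By the maximality of $X$,
\begin{equation}\label{inX}
\text{every element of $S$ which is quadratic on all $K$-factors of $X$ lies in $X$.}
\end{equation}
Let $Z$ be maximal among the $K$-invariant abelian subgroups of $X$. Let $D\geq Z$ be maximal among the abelian normal subgroups of $S$. Then $D=C_S(D)$ and $\mu_\F(D)=\mu_{\F'}(D)=|D|$. Also $D\leq X$ by \eqref{inX}. Set $U=C_K(D)$. Then $[X,U]\leq D$, so $U$ is a $p$-group acting quadratically on $X$.

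The two systems agree on $D$, and hence on every conjugate of $D$. So each element of $K$ restricts on $D$ to a morphism of both systems. Lemma~\ref{Extend}(b) gives $K=UH=UH'$, and Lemma~\ref{Index} gives $K=NH=NH'$. Thus every element of $U$ has a conjugate which acts on the $K$-factors of $X$ as some element of $S$ does. By \eqref{inX} this action is trivial, so $U\leq N$. By \eqref{inX} again, $N\cap H=\Inn(X)=N\cap H'$. Therefore
\[N=U\Inn(X)\qquad\text{and}\qquad G/X\cong K/N\cong G'/X.\]
The isomorphism $G/X\cong G'/X$ is the identity on $S/X$. For $g\in G$, let $g'\in G'$ be an element with the same image in $K/N$.

Set $Y=C_X(Z)\geq D$. The group $([Y,Y]\cap Z_2(Y))Z(Y)$ is abelian and $K$-invariant, so it equals $Z$. Hence $[Y,Y]\leq Z=Z(Y)$. Since $C_N(Z)=U\Aut_Y(X)$ is normal in $K$, the subgroup $[Y,C_N(Z)]Z$ of $D$ is $K$-invariant. So $[Y,U]\leq Z$.

Let $Y^+$ be the abelian group which corresponds to $Y$ under the Baer correspondence, so that $xy=x+y+\frac12[x,y]$. It is a $G$-module, and it contains $D$ as an $S$-submodule.

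\smallskip

\emph{Step~2:} We describe certain automorphisms by cohomology classes. For $X\leq R\leq S$, let $\mathcal{A}(R)$ be the group of automorphisms of $R$ which restrict on $X$ to elements of $N$ and are trivial on $R/X$. After multiplying $\alpha\in\mathcal{A}(R)$ by an element of $\Aut_X(R)$, we may assume that $\alpha$ centralizes $D$. Then $r\mapsto r^{-1}r^\alpha$ is a cocycle with values in $D$ which vanishes on $D$. Write $[\alpha]\in H^1(R,D)$ for its class.

The map $\alpha\mapsto[\alpha]$ is a homomorphism with kernel $\Aut_X(R)$. Its image $\Theta(R)$ consists of the classes whose restriction to $X$ lies in $\Theta(X)$. As $\Theta(X)$ is $S$-invariant, the groups $\Theta(R)$ are closed under restriction and transfer. Moreover, $\Theta(R)$ maps injectively to $H^1(R,Y^+)$: if the coboundary $r\mapsto y-y^r$ vanishes on $D$, then $y\in C_Y(D)=D$.

\smallskip

\emph{Step~3:} We show that $[\alpha^g]=[\alpha]^g$ in $H^1(R^g,Y^+)$, whenever $\alpha\in\mathcal{A}(R)$, $g\in G$ and $R^g\leq S$. This needs proof, because $g$ need not normalize $D$.

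Take $\alpha$ to centralize $D$, and set $\beta=\alpha^g$. Then $\beta$ centralizes $D^g$, and $[\alpha]^g$ is the class of $r\mapsto r^{-1}r^\beta\in D^g$. By Step~1, $\beta$ acts on $Y^+$ as $w\mapsto w+f(w)$ for some $f\in\Hom(Y/Z,Z)$. Choose $y\in X$ such that $\beta c_y$ centralizes $D$. Then $y$ centralizes $Z$, so $y\in Y$. Fix $r\in R^g$, and set $d=r^{-1}r^\beta$ and $e=r^{-1}r^{\beta c_y}$. Then
\[e=(y^r)^{-1}dy=d+y-y^r+\tfrac12\bigl([d,y]-[y^r,y]-[y^r,d]\bigr).\]
Since $\beta$ fixes $d$ and $\beta c_y$ fixes $e$, we have
\[0=f(e)+[e,y]=f(y)-f(y^r)+[d,y]-[y^r,y].\]
Since $(y^r)^\beta=(y^\beta)^{rd}$, we have $f(y^r)=f(y)^r+[y^r,d]$. These three equations give $e-d=w-w^r$, where $w=y-\frac12f(y)$. So the two cocycles are cohomologous.

\smallskip

\emph{Step~4:} We define $\gamma$ and prove (H1). For $g\in G$, let $\theta_g\in\mathcal{A}(S\cap S^g)$ be conjugation by $g^{-1}$ in $G$ followed by conjugation by $g'$ in $G'$. Its class does not depend on the choice of $g'$, and $[\theta_s]=0$ for $s\in S$. By Step~3,
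\[[\theta_{gh}]=[\theta_g]^h+[\theta_h]\qquad\text{on }S\cap S^h\cap S^{gh}.\]
For $X\leq R\leq S$, set
\[\xi_R=\sum_{SgR\in S\backslash G/R}\tr_{R\cap S^g}^R[\theta_g]\in\Theta(R).\]
By the Mackey formula, $\xi_S$ restricts to $\xi_R$. If $h\in G$ and $R^h\leq S$, then a computation in $H^1(R^h,Y^+)$ gives
\[(\xi_R)^h=\sum_{SgR}\tr_{R^h\cap S^{gh}}^{R^h}\bigl([\theta_{gh}]-[\theta_h]\bigr)=\xi_{R^h}-|G:S|\,[\theta_h].\]
Choose $\gamma\in\mathcal{A}(S)$ centralizing $D$ with $|G:S|\,[\gamma]=\xi_S$. Then $(\gamma|_R)^h\theta_h$ and $\gamma|_{R^h}$ agree modulo $\Aut_X(R^h)$. This says that $\gamma^{-1}c_h\gamma$ and $c_{h'}$ agree on $R$ up to conjugation by an element of $X$. Hence $N_\F(X)^\gamma=N_{\F'}(X)$. As $X^\gamma=X$, the subgroup $X$ is normal in every group $M$ as in (H1). So (H1) holds.

\smallskip

\emph{Step~5:} We prove (H2). Since $\gamma$ permutes the accessible subgroups, and $\F$ and $\F'$ agree on them, it suffices to show that $\gamma|_A$ lies in $\F$ for every accessible $A$. By the Mackey formula, the restriction of $\xi_S$ to $A$ is
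\[\sum_{SgA}\tr_{A\cap S^g}^A[\theta_g]\in H^1(A,D).\]

We claim that the terms with $A\not\leq S^g$ vanish. If $|A:A\cap D|\leq p$, then $A\cap S^g=A\cap D$, and $[\theta_g]$ is zero there. Suppose instead that $[D,a,a,a]=1$ for all $a\in A$. Then $1+a+\dots+a^{p-1}$ acts on $D$ as $p$ times an automorphism. So every cocycle $\eta$ on a subgroup of $A$ satisfies $p\eta=0$. If $A=A_1\times\gen{x}$ and $\eta$ is a cocycle on $A_1$, then its transfer sends $x$ to $\eta(x^p)=0$, and sends $a\in A_1$ to $\sum_i\eta(a)^{x^i}=0$. So all transfers from proper subgroups of $A$ vanish.

Thus the restriction of $[\gamma]$ to $A$ equals that of $[\theta]$, for some product $\theta\in\mathcal{A}(AX)$ of automorphisms $\theta_g$. So $\gamma$ and $\theta$ agree on $A$ up to conjugation by an element of $X$. Now $\theta$ is a composite of morphisms of $\F$ and $\F'$. These systems agree on elementary abelian subgroups, so $\gamma|_A$ lies in $\F$.
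\end{proof}

\section{The proof of Theorem~\ref{A}}\label{S:Equal}

\textbf{In this section, $p\geq 13$, and $\F_1$ and $\F_2$ are saturated fusion systems over $S$ which satisfy (H1) and (H2) for some $D=C_S(D)\unlhd S$.}

\smallskip

By Proposition~\ref{Twist}, it suffices to prove $\F_1=\F_2$. Assume this is false. Call a local group $M$ of $\F_i$ with Sylow subgroup $T$ \emph{foreign} if $\F_T(M)\not\subseteq\F_{3-i}$. Foreign groups exist by Alperin's fusion theorem. Choose one with $|T|$ maximal, then with $P:=O_p(M)$ of maximal order, and then with $|M|$ minimal. Write $\F=\F_i$ and $\F'=\F_{3-i}$, and set
\[H=\Aut_\F(P),\qquad H'=\Aut_{\F'}(P),\qquad K=\gen{H,H'}.\]
Bars denote images in $\Out(P)$. We obtain a contradiction in six steps.

\smallskip

\emph{Step~1:} We show that $\ov H$ and $\ov{H'}$ have the common Sylow $p$-subgroup $\ov T$, that $O_p(\ov H)=1$, and that $N_{\ov H}(\ov R)=N_{\ov{H'}}(\ov R)$ for $1\neq\ov R\unlhd\ov T$. We also show:
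\begin{equation}\label{push}
\text{if $Q\leq P$, $Q\unlhd M$ and $C_T(Q)\leq Q$, then $N_S(Q)=T$.}
\end{equation}

The model of $N_{\F_j}(S)$ is inactive for $j=1,2$, so $\Aut_\F(S)=\Aut_{\F'}(S)$ by (H1). By Alperin's fusion theorem and the maximality of $|T|$, the two systems therefore agree on all subgroups of order at least $|T|$.

Let $Q$ be as in \eqref{push}, and choose $\phi\in\Hom_\F(N_S(Q),S)$ with $Q^\phi$ fully normalized. Suppose first that $Q$ is $\F$-centric. If $|N_S(Q^\phi)|>|T|$, then $N_\F(Q^\phi)\subseteq\F'$. As $\phi|_T$ lies in $\F'$, this gives $\F_T(M)\subseteq\F'$, a contradiction. So $Q$ is fully normalized with $N_S(Q)=T$. This applies in particular to $P$. For general $Q$ we thus have $N_S(P^\phi)=T^\phi$, so the normalizer of $P^\phi$ in $C_S(Q^\phi)$ lies in $P^\phi$. Hence $C_S(Q^\phi)\leq P^\phi$, and $Q$ is centric after all. This proves \eqref{push}.

Since the systems agree on $T$, the subgroup $P$ is fully normalized and centric in $\F'$ too. If $P<R\unlhd T$, then the normalizers of $R$ in the models of $N_\F(P)$ and $N_{\F'}(P)$ are not foreign, by the maximality of $|P|$. The remaining assertions follow.

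\smallskip

\emph{Step~2:} We determine the structure of $M$. No proper overgroup of $T$ in $M$ is foreign. So $\F_T(M)$ is not generated by the fusion systems of such overgroups. We deduce first:
\begin{equation}\label{normal}
\text{if $M_0\unlhd M$ and $T_0:=T\cap M_0\not\leq P$, then $M=M_0T$.}
\end{equation}
Indeed, let $g\in M$ and $R,R^g\leq T$. By Sylow's theorem in $M_0$ and then in $N_{M_0R}(T_0)$, there is $g_0\in M_0$ with $g_0^{-1}g\in N_M(T_0)$ and $R^{g_0}\leq T_0R$. So $\F_T(M)$ is generated by the fusion systems of $M_0T$ and of the proper subgroup $N_M(T_0)$.

The group $M$ is active. For $T=S$ this is (H1), and for $T<S$ it follows from \eqref{push} and Lemma~\ref{Puig}(b). Fix a small element $b$ which is quadratic and non-trivial on some $M$-factor of $P$. Let $M_0$ be the kernel of this factor, and use hats for images in $M/M_0$. As $\widehat M$ is not a $p$-group, \eqref{normal} shows that $M_0/P$ is a $p'$-group. Theorem~\ref{Quadratic} applies to the normal closure $\widehat L$ of $\widehat b$, and $\widehat M=\widehat L\widehat T$ by \eqref{normal}. The group $M$ acts on the building of $\widehat L$, and $T$ fixes a chamber $c$. Let $B$ be the stabilizer of $c$ in $M$.

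We claim that $T$ has a single orbit on the nodes. For an orbit $\mathcal{O}$, let $M_{\mathcal O}$ be the stabilizer of the residue of type $\mathcal O$ containing $c$. Let $R,R^g\leq T$, so that $R$ fixes $c$ and $c^{g^{-1}}$. The projection of $c^{g^{-1}}$ to an $R$-invariant residue is fixed by $R$. Projecting repeatedly, we find $R$-fixed chambers $c=c_0,\dots,c_n=c^{g^{-1}}$ such that consecutive chambers share a residue whose type is an orbit. By Sylow's theorem in $B$, there are $g_j\in M$ with $c_j^{g_j}=c$ and $R^{g_j}\leq T$, where $g_0=1$ and $g_n=g$. Each $g_j^{-1}g_{j+1}$ lies in some $M_{\mathcal O}$. So the systems $\F_T(M_{\mathcal O})$ generate $\F_T(M)$, and the claim follows. Thus the components of $\widehat L$ have rank one and are permuted transitively by $T$.

Finally, $B$ contains every proper overgroup of $T$. For suppose $T\leq M_1\not\leq B$. Then $M=M_0M_1$. Let $P\leq R\leq T$ and $R^g\leq T$, and write $g=km$ with $k\in M_0$ and $m\in M_1$. Both $R$ and $R^k$ are Sylow subgroups of $(M_0\cap M_1)R$, so we can arrange that $R^k=R$. Hence $\F_T(M_1)$ and $\F_T(M_0T)$ generate $\F_T(M)$. As $M_0T\leq B$, we get $M_1=M$.

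\smallskip

\emph{Step~3:} Let $\W$ be a finite abelian $p$-group with an action of $\ov M$, such that $b$ has degree less than $p$ on all composition factors. We show that restriction
\begin{equation}\label{control}
H^*(\ov M,\W)\longrightarrow H^*(\ov B,\W)
\end{equation}
is an isomorphism.

By the five lemma, we may assume that $\W$ is simple. If the $p'$-group $\ov{M_0}$ acts non-trivially, both sides vanish. Otherwise, by the Lyndon--Hochschild--Serre spectral sequence, it suffices to compare $\widehat L$ with its Borel subgroup. After extending scalars, $\W$ is a direct sum of tensor products $\W_1\otimes\dots\otimes\W_r$ of simple modules for the components $L_j$ of $\widehat L$. No $\W_j$ is the Steinberg module, since otherwise a conjugate of $\widehat b$ would act freely on the tensor product and so have degree $p$.

Let $B_j$ be the Borel subgroup of $L_j$. Restriction $H^n(L_j,\W_j)\to H^n(B_j,\W_j)$ is bijective for $n>0$, because distinct Sylow $p$-subgroups of $L_j$ intersect trivially. It is bijective for $n=0$, because the permutation module on the cosets of $B_j$ is the sum of the trivial module and the Steinberg module. Now apply the K\"unneth formula.

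\smallskip

\emph{Step~4:} We show that $K=O_p(K)H'$ if $T=S$. Choose $C\leq P$ as in Theorem~\ref{Critical}(b), and let $\V$ be the sum of the $\Aut(P)$-factors of $C$. This is an $\Out(P)$-module whose kernel is a $p$-group. For each maximal abelian subgroup $A$ of $C$, the $p$-group $C_{\Aut(P)}(A)$ centralizes $C/A$ and so is quadratic on $\V$. Since $C$ is normal in $S$ and has class at most $2$, all its abelian subgroups are accessible. By (H2), each element of $K$ restricts on each such $A$ to a morphism of $\F'$.

If $\mu_{\F'}(A)=|C_P(A)|$ for some such $A$, then $K=C_K(A)H'$ by Lemma~\ref{Extend}(b), and Lemma~\ref{Index} applies. So by (H2) and Lemma~\ref{Extend}(a), we may assume that $\ov{C_H(A)}\neq 1\neq\ov{C_{H'}(A)}$ for all such $A$. We may also assume $H\not\leq H'$.

Choose $A$ normal in $S$. Then $\ov{C_H(A)}$ is a non-trivial normal subgroup of $\ov T$, so Lemma~\ref{Compare} applies to $\ov H$, $\ov{H'}$ and $\V$. In its notation, $\ov{C_H(A)}\leq J$. Choose $n\in H$ such that $J^{\ov n}$ is opposite to $J$ in $L$. If $H'\leq H$, then $\ov{C_{H'}(A^n)}\leq J^{\ov n}\cap N_{\ov H}(J)=1$, a contradiction. So $H'\not\leq H$, and Lemma~\ref{Compare}(b) gives the assertion.

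\smallskip

\emph{Step~5:} We show that $K=O_p(K)H'$ if $T<S$.

Let $Q$ be the largest subgroup of $T$ which is normal in both $M$ and $N_S(T)$. If $C_T(Q)\leq P$, then $C_T(Q)=C_P(Q)$ is normal in both groups and so lies in $Q$. This contradicts \eqref{push}. Hence, by \eqref{normal}, the group $E:=O^p(M)$ centralizes $Q$, and so $M/Q$ has characteristic $p$. The normalizers of the non-trivial characteristic subgroups of $T/Q$ are proper, so they lie in $B/Q$.

By Theorem~\ref{CGT} and \eqref{normal}, the group $\ov E$ is a direct product of copies of $\SL_2(q)$ which are permuted transitively by $T$. Moreover,
\[\N:=[P/Q,E]=\N_1\oplus\dots\oplus\N_r\]
is the sum of their natural modules. The group $P$ centralizes $\N$, and $\ov T$ is faithful on $\N$ by \eqref{normal}. Set $J=\ov T\cap\ov E$.

\smallskip

(i) \emph{The structure of $P$.} Let $\tau\in E$ be an involution which inverts $\N$. Then $\ov\tau\in Z(\ov M)$. Set $V=[P,\tau]\leq E$ and $Z_0=[V,V]$. Since $\tau$ inverts $V/Z_0$ and $E$ centralizes $Q$, we have $Z_0=V\cap Q\leq Z(V)$. We identify $V/Z_0$ with $\N$. Then $Z_0$ is elementary abelian and central in $P$. The $p$-th power map $V\to Z_0$ is a $\tau$-equivariant homomorphism, so $V$ has exponent $p$. By the three subgroups lemma, $C_P(\tau)$ centralizes $V=[V,\tau]$. So there is an $M$-invariant decomposition
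\[P/Z_0=\N\times C_P(\tau)/Z_0.\]
Let $\pi$ be the projection onto $\N$. Since $E$ centralizes $P/V$, the group $J$ is quadratic on $P/\Phi(P)$.

We check that $Z_0\leq D$. If $D\cap T\leq P$, then $D\leq P$, so $Z_0\leq C_S(D)=D$. Otherwise $\ov{D\cap T}$ meets $Z(\ov T)$ non-trivially. An element of $Z(\ov T)$ centralizes $J$, so it acts $\mathbb{F}_q$-linearly on each $\N_j$ and lies in $J$. Hence $[V,D\cap T]Z_0$ contains the preimage $V_+$ of $[\N,J]$, and so $[V_+,V]\leq D$. The $E$-conjugates of $V_+$ generate $V$, and $E$ centralizes $Z_0$. Thus $Z_0=[V_+,V]\leq D$.

\smallskip

(ii) \emph{A reduction.} We may assume $H\not\leq H'$. Apply Lemma~\ref{Compare} with $\V=P/\Phi(P)$. The group $L$ of that lemma contains $\ov E$. The subgroup $\ov E\,\ov T\cap L$ is a $\ov T$-invariant overgroup of $\ov T\cap L$ which does not normalize it, so it equals $L$. Hence $L=\ov E$. In particular, $V$ and $Z_0$ are $H$-invariant. By Lemma~\ref{Compare}, it remains to exclude the case $\ov{H'}=N_{\ov H}(J)$. Assume that this case occurs.

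\smallskip

(iii) \emph{An accessible subgroup.} In each $\N_j$, choose an $\mathbb{F}_q$-line $\ell_j\neq C_{\N_j}(J)$. The group $J$ acts regularly on the set of such choices. So the stabilizer $\Sigma$ of $\{\ell_1,\dots,\ell_r\}$ in $\ov T$ is a complement to $J$, and it is transitive on these lines.

The stabilizer of $\ell_1$ in $\Sigma$ induces a $p$-group of semilinear maps on $\ell_1$, which is conjugate to a group of field automorphisms. By the normal basis theorem, some $v\in\ell_1$ generates a free module for this induced group. Then the orbit $v^\Sigma$ is a basis of a permutation module $\W\leq\N$. This module is faithful, since a linear $p$-element which fixes two lines of $\N_j$ is trivial on $\N_j$. The sum $x$ of the orbit spans the socle of $\W$, and it has a non-zero component in every $\ell_j$.

Let $A$ be the preimage of $\gen{x}$ in $V$. It is accessible, as $Z_0\leq D$. Let $\Lambda$ be the group of automorphisms of $A$ which normalize $Z_0$ and are trivial on $A/Z_0$. Let $P_1\leq N_S^\Lambda(A)$ be the preimage of $\Sigma$ in $T$.

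\smallskip

(iv) \emph{A contradiction.} The stabilizer of $x$ in $\ov H$ contains $J^-\Sigma$, where $J^-$ is the Sylow subgroup of $\ov E$ centralizing all $\ell_j$. This group has order $|\ov T|$, so it is conjugate to $\ov T$. Hence the number in \eqref{nu} is at least $|T|$ for $\F$. By (H2), the same holds for $\F'$. So there is $\phi\in\Hom_{\F'}(P_1,S)$ such that $S_1:=N_S^{\Lambda^\phi}(A^\phi)$ has order at least $|T|>|P_1|$.

The stabilizer of $x$ in $\ov{H'}$ meets the normal subgroup $J$ trivially, so $\Sigma$ is a Sylow subgroup of it. Therefore $N_{S_1}(P^\phi)=P_1^\phi$. An element of $N_{S_1}(P_1^\phi)\setminus P_1^\phi$ now yields an automorphism $\alpha$ of $P_1$ which normalizes $Z_0$, fixes $x$, and satisfies $P^\alpha\neq P$.

The abelian normal subgroup $\N^\alpha$ of $P_1/Z_0$ acts quadratically on $\N$. No non-trivial element of $\Sigma$ is quadratic on the faithful permutation module $\W$. So $\N^\alpha\leq P/Z_0$, and $\alpha\pi\colon\W\to\N$ is defined. Its kernel is a submodule which does not contain $x$, so it is injective. If $s\in P_1$ and $s^\alpha\in P$, then $s^\alpha$ centralizes $\N$. Hence $s$ centralizes $\W$, and $s\in P$. Thus $P^\alpha=P$, a contradiction.

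\smallskip

\emph{Step~6:} We show that $M$ is not foreign. Set $N=O_p(\ov K)$. We have $N\cap\ov{H'}\leq N\cap\ov T\leq O_p(\ov H)=1$. So $\ov K=N\rtimes\ov{H'}$ by Steps~4 and~5. By Lemma~\ref{Degree}, the element $b$ has degree at most $11<p$ on the $M$-factors of $N$.

Let $N=N_0>N_1>\dotsb$ be a $\ov K$-invariant central series with elementary abelian factors, and suppose $\ov M\leq\ov{H'}N_j$. Taking the $N_j$-component defines a cocycle $\ov M\to N_j/N_{j+1}$. It vanishes on $\ov B$, as $B$ is not foreign. By \eqref{control} in degree $1$, it is the coboundary of an element fixed by $\ov B$. By \eqref{control} in degree $0$, it is zero. So $\ov M\leq\ov{H'}N_{j+1}$, and by induction $\ov M\leq\ov{H'}$.

Let $M'$ and $B'$ be the preimages of $\ov M$ and $\ov B$ in the model of $N_{\F'}(P)$. The groups $M$ and $M'$ are extensions of $P$ by $\ov M$ with the same outer action. They differ by a class in $H^2(\ov M,Z(P))$ which vanishes on $\ov T$, and is therefore zero. So there is an isomorphism $\psi\colon M\to M'$ which is the identity on $P$ and on $\ov M$.

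As $B$ is not foreign, $\F_T(B)\subseteq\F_T(B')$. Equality holds, because $B$ and $B'$ induce the same automorphisms of $P$, and a morphism between overgroups of $P$ is determined by its restriction to $P$ up to conjugation by $Z(P)$. By the uniqueness of models, there is an isomorphism $\chi\colon B\to B'$ which is the identity on $T$. The automorphism $\psi\chi^{-1}$ of $B$ is trivial on $P$, so it is given by a cocycle $\ov B\to Z(P)$. By \eqref{control}, this cocycle extends to $\ov M$. We can therefore modify $\psi$ so that it is the identity on $T$. Then $\F_T(M)=\F_T(M')\subseteq\F'$. This contradiction completes the proof of Theorem~\ref{A}.

\section{Examples and consequences}

\begin{proof}[Proof of Proposition~\ref{C}(a)]
For $p=7$ and $p=11$, the group $\SL_2(p)$ has two non-conjugate subgroups $W$ and $W'$ of order $p^2-1$. They are binary octahedral for $p=7$ and binary icosahedral for $p=11$. Being $p'$-groups, they act freely on the non-zero vectors of $\Fp^2$, and hence transitively.

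Let $E=\Fp^2\times\Fp$ be extraspecial of exponent $p$, with $\SL_2(p)$ acting by $(v,t)^w=(vw,t)$. Let
\[B=\gen{a,b\mid a^{p^2}=b^{p^2}=1,\ b^a=b^{1+p}}.\]
Let $S$ be the central product of $E$ and $B$ in which $Z(E)=\gen{a^p}$, and let $\SL_2(p)$ act trivially on $B$. Set $\F=\F_S(S\rtimes W)$ and $\F'=\F_S(S\rtimes W')$.

As $[E,E]\cap[B,B]=1$, every abelian subgroup of $S$ lies in $\gen{e}B$ for some $e\in E$. Since $e^W=e^{W'}$, the two systems agree on it.

Every automorphism of $S$ normalizes $\Omega_1(S)=E\gen{b^p}$, its derived subgroup $\gen{a^p}$, its centralizer $B$, and $[B,B]=\gen{b^p}$. Modulo $\Phi(B)$, it thus sends $a$ to $a^i$ and $b$ to $b^j$ for some $i$ and $j$. The relation $[b,a]=b^p$ forces $i\equiv 1\pmod p$. So the automorphism centralizes $Z(E)$ and has determinant $1$ on $S/B\cong\Fp^2$. It cannot carry $W$ to $W'$, and therefore $\F\not\cong\F'$.
\end{proof}

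\begin{proof}[Proof of Proposition~\ref{C}(b)]
Let $H$ be a Frobenius group on a set $\Omega$ in which the stabilizer $U$ of a point $o$ has order $p$. Let $F$ be the free group on $a$, $b$ and elements $n_i$ for $i\in\Omega\setminus\{o\}$, and set $n_o=1$. Define two actions of $H$ on $F$. In both, $n_i^h=n_{ih}n_{oh}^{-1}$ and $a^h=a$. In the first, $b^h=b$, and in the second, $b^h=n_{oh}bn_{oh}^{-1}$. The two actions agree on $U$. They also induce the same faithful action on $F/\lambda_2$, where $(\lambda_k)$ is the lower $p$-central series of $F$.

For $k\geq 2$, set $X_k=F/\lambda_k$, and let $G_k$ and $G_k'$ be the two semidirect products $X_k\rtimes H$. They have characteristic $p$ and the common Sylow subgroup $S_k=X_k\rtimes U$. As $p$ is odd, the $p$-th power map embeds each factor of $(\lambda_k)$ in the next \cite[Section~VIII.1]{HB}. So the elements of order $p$ in $X_k$ lie in $\lambda_{k-1}/\lambda_k$, where the two actions agree. A subgroup of $S_k$ which is not contained in $X_k$ is conjugated into $S_k$ only by elements of $S_k$. Hence the two fusion systems agree on all elementary abelian subgroups.

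Suppose they are isomorphic for all $k$. Then $G_k\cong G_k'$ by the uniqueness of models. Let $\widehat F$ be the pro-$p$ completion of $F$. By compactness, the two groups $\widehat F\rtimes H$ are isomorphic. So in the second group, some complement $H_1$ to $\widehat F$ centralizes two elements of $\widehat F$ which are independent modulo $\Phi(\widehat F)$.

Let $\Psi$ be the closure of $\gen{a,b}$. Then $\widehat F\rtimes U$ is the free pro-$p$ product of $U\times\Psi$ and a free pro-$p$ group. In such a product, a finite subgroup is conjugate into a factor, and a factor contains the centralizer of each of its non-trivial elements \cite{HR}. So we may assume $U\leq H_1$, and $C_{\widehat F}(U)=\Psi$. The two independent elements then generate $\Psi$, so $H_1$ centralizes $a$ and $b$.

Take $hf\in H_1$ with $h\in H\setminus U$ and $f\in\widehat F$, and set $n=n_{oh}$. Then $a^f=a$ and $(nbn^{-1})^f=b$. This is impossible in a finite $p$-quotient in which $a$ and $b$ have the same image and this image does not commute with the image of $n$.
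\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $E$ be Morava $E$-theory of height $n$, where $n$ is at least the rank of $S$. By \cite[Theorem~C]{HKR}, each class in $E^*(BG)$ has a character, which is a function on the conjugacy classes of commuting $n$-tuples of $p$-elements of $G$, and these characters span all such functions.

The classes coming from complex cobordism already span. Indeed, by \cite[Theorem~D]{HKR}, the transfers from abelian $p$-subgroups $A$ span, and $E^*(BA)$ is spanned by monomials in Chern classes. So in either case, the image of $h^*(BG)$ in $h^*(BS)$ determines which commuting $n$-tuples in $S$ are conjugate in $G$. Hence $\F_S(G)$ and $\F_S(G')$ agree on all abelian subgroups. Part (a) follows from Theorem~\ref{A} and from the Martino--Priddy conjecture, proved for odd primes in \cite{Ol}.

By Quillen's stratification theorem \cite{Q}, two embeddings of an elementary abelian $p$-group into $G$ are conjugate if and only if they induce the same map on mod $p$ cohomology modulo nilpotent elements. So under the hypothesis of (b), the two fusion systems agree on elementary abelian subgroups, and Theorem~\ref{B} applies.
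\end{proof}

\end{document}
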